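\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\def\RR{{\mathbb R}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{Def}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title[Hessian equations outside unbounded convex sets]{An over-determined problem for Hessian equations outside unbounded convex sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study convex solutions of the $k$-Hessian equation, $k\ge2$, outside a closed convex set, with constant Dirichlet and Neumann data. The set may be unbounded, and nothing is prescribed at infinity. We prove that a solution depending on more than $k$ variables has a unique quadratic blow-down and that, modulo lines, the set is bounded or has exactly one direction of recession. When the Neumann constant is zero, we find all the solutions. This classifies the global convex solutions of the obstacle problem for all the operators between the Laplacian and the Monge-Amp\`ere operator.
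\end{abstract}

\maketitle

\section{Introduction}

Let $\sigma_k(M)$ be the $k$-th elementary symmetric function of the eigenvalues of a real symmetric $d\times d$ matrix $M$. Serrin \cite{Se} proved that balls are the only smooth bounded domains in which $\Delta u=1$ has a solution with constant Dirichlet and Neumann data. Brandolini-Nitsch-Salani-Trombetti \cite{BNST} extended this to $\sigma_k(D^2u)=1$.

Wang-Wang \cite{WW} found that the exterior problem behaves differently. Following Caffarelli-Li \cite{CL}, they prescribed a quadratic polynomial with positive definite Hessian at infinity. They obtained bounded domains, other than balls, outside which the over-determined problem has a strictly convex solution.

In this paper, we ask for all the convex solutions when the domain need not be bounded and nothing is prescribed at infinity. For a closed convex set $K$ with $\emptyset\ne K\ne\RR^d$ and a constant $\beta\ge0$, we consider
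\begin{equation}\label{eq}
\sigma_k(D^2u)=1\quad\text{in }\RR^d\setminus K,
\end{equation}
\begin{equation}\label{bc}
u=0,\quad \partial u/\partial\nu=\beta\quad\text{on }\partial K.
\end{equation}

\begin{Def}
A solution is a convex function $u\ge0$ on $\RR^d$ with $\{u=0\}=K$, which is $C^2$ in $\RR^d\setminus K$, satisfies \eqref{eq}, and satisfies $u(x)/\dist(x,K)\to\beta$ as $x\notin K$ tends to any point of $\partial K$.
\end{Def}

No regularity of $\partial K$ is assumed. The rescaling $u_R(x)=R^{-2}u(Rx)$ replaces $\beta$ by $\beta/R$. Thus $\beta=0$ is the model case at large scales. It is the obstacle problem $\sigma_k(D^2u)=\chi_{\{u>0\}}$.

For the Laplacian, i.e., $k=1$ and $\beta=0$, a set $K$ with interior is a half-space, an ellipsoid, a paraboloid, or a cylinder over one of them. After a long history, this was proved by Eberle-Figalli-Weiss \cite{EFW}, following Eberle-Shahgholian-Weiss \cite{ESW} in high dimensions. For the Monge-Amp\`ere equation, i.e., $k=d$ and $\beta=0$, Jin-Tu-Xiong \cite{JTX} proved that $K$ is a point, an ellipsoid or a paraboloid. For uniformly elliptic operators and compact $K$, we refer to Eberle-Yu \cite{EY} and Cao-Li \cite{CaoLi}.

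For $2\le k\le d-1$, there is no Newtonian potential, no affine invariance, and no a priori quadratic growth. Even the Liouville theorem for convex entire solutions is recent. It is due to Zhou-Zhu \cite{ZZ} for $k\ge3$, and to Chang-Yuan \cite{CY} for $k=2$. We know of no earlier classification with unbounded $K$ in this range.

\subsection{Main results}

Let $\mathcal A_k$ be the set of matrices $A\ge0$ with $\sigma_k(A)=1$, and put $p_A(x)=\frac12x\cdot Ax$. We denote the recession cone of $K$ by $K_\infty=\{y:K+y\subset K\}$. The paraboloid solution of the Monge-Amp\`ere obstacle problem in $\RR^k$ is
\[
\varpi(y)=\frac{k^{(k+1)/k}}{k+1}\max\Big\{\tfrac12(y_1^2+\dots+y_{k-1}^2)-y_k,\,0\Big\}^{(k+1)/k}.
\]

For $\beta=0$, we obtain the complete list of solutions.

\begin{thm}\label{A}
Let $2\le k\le d$ and $\beta=0$. Given $A\in\mathcal A_k$ and $e\in\ker A$ with $|e|\in\{0,1\}$, there exists a solution $U_{A,e}$ whose zero set $K$ has nonempty interior, such that
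\begin{equation}\label{data}
U_{A,e}=p_A+O(|x|^{19/10})\ \text{ as }|x|\to\infty,\qquad K_\infty=\{y\in\ker A:\ y\cdot e\ge0\}.
\end{equation}
Every solution of \eqref{eq}-\eqref{bc} has exactly one of the following forms:
\begin{enumerate}[\rm(i)]
\item $p_A(x-a)$, with $A\in\mathcal A_k$ and $a\in\RR^d$;
\item $\kappa^2U_{A,e}((x-a)/\kappa)$, with $\kappa>0$, $a\in\RR^d$ and a unique pair $(A,e)$;
\item $\varpi(Jx+a)$, with $a\in\RR^k$ and $J:\RR^d\to\RR^k$ linear, $\det(JJ^T)=1$.
\end{enumerate}
\end{thm}

The solutions with $e=0$ play the role of the ellipsoids, and those with $e\ne0$ play the role of the paraboloids. The next theorem holds for every Neumann constant. In particular, it applies to the Serrin condition $\beta=1$.

\begin{thm}\label{B}
Let $2\le k\le d-1$ and $\beta\ge0$. Let $u$ be a solution such that $K$ contains no affine subspace of dimension $d-k$. Then there exists $A\in\mathcal A_k$ such that
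\begin{equation}\label{rate}
u=p_A+O(|x|^{19/10})\quad\text{as }|x|\to\infty,
\end{equation}
and $K_\infty$ is either $\ker A$ or a half-space of $\ker A$.
\end{thm}

For strictly convex solutions there are therefore only two possibilities. Either $K$ is bounded and $A>0$, or $K$ has a single direction of recession, which spans $\ker A$. In the second case, the behavior at infinity determines the domain.

\begin{thm}\label{C}
Let $2\le k\le d-1$. Let $u,v$ be solutions with the same $\beta\ge0$, and suppose that $\{u=0\}$ is unbounded and contains no line. If $u-v=O(|x|^\mu)$ for some $\mu<1$, then $v$ is a translate of $u$ along the line of recession of $\{u=0\}$.
\end{thm}

\begin{rem}
The hypothesis on $K$ in Theorem \ref{B} cannot be dropped, since the solutions in {\rm(iii)} grow faster than quadratically. Theorem \ref{A} also holds for convex viscosity solutions of the obstacle problem, by Corollary \ref{weak}. The exponent $19/10$ is not optimal.
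\end{rem}

\subsection{Questions and comments}

For $\beta>0$, our results concern the shape and the uniqueness of unbounded domains. We do not prove their existence.

\begin{question}
Let $\beta>0$, and let $A\in\mathcal A_k$ have a one-dimensional kernel. For which growth of $u$ along $\ker A$ does \eqref{eq}-\eqref{bc} have a solution satisfying \eqref{rate}?
\end{question}

The case $k=d$, $\beta>0$ with $K$ unbounded is not treated here. Our proof uses an interior regularity theorem from the preprint \cite{ZZ}, which we state as Theorem \ref{ZZ}.

\subsection{Outline of the proof}

After removing the lines of $K$, the main case is $k\le d-1$. The proof has three steps.

Step 1. We rescale $u$ by ellipsoids which follow the sublevel sets in their $k$ shortest directions and are round in the $d-k+1$ longest ones. The limits may solve more degenerate equations. If the limit of $K$ has interior and the ellipsoids degenerate, a linear function is a barrier for the differences of translates of $u$, and it enlarges the cone $K_\infty$. This contradiction is the heart of the paper. It needs two long directions, which explains the exceptional solutions (iii).

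Step 2. All the limits are then quadratic polynomials. A Harnack argument shows that $K$ is thin at a power rate, and \eqref{rate} follows.

Step 3. At large scales, the difference of two solutions with the same blow-down is close to an affine function. We remove this function by a translation and a dilation, and obtain the uniqueness. The same estimate gives the existence.

Several ideas come from earlier work. Enlarging a cone of monotonicity goes back to Caffarelli \cite{Ca}. Estimating $K$ by the values of $u$ on the opposite side appears in \cite{Sa05,JTX}. The approximation on large ellipsoids follows \cite{CL}. Ordering and sliding solutions is used in \cite{ESW,EFW}. Lemma \ref{growth} is a three-circles argument in the spirit of Simon \cite{Si}.

The comparison principles are collected in Section 2. Step 1 occupies Sections 3 and 4, and Step 2 occupies Sections 4 and 5. Theorems \ref{B} and \ref{C} are proved in Section 6, and Theorem \ref{A} in Section 7.

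\section{The Comparison Principles}

We write $\lambda_1(M)\ge\dots\ge\lambda_d(M)$ for the eigenvalues of $M$. Put $\Gamma_k=\{M:\sigma_j(M)>0,\ 1\le j\le k\}$ and $|x|_G=(x\cdot Gx)^{1/2}$. For $M,N\ge0$, the number $\sigma_k(M)$ is comparable to $\lambda_1(M)\cdots\lambda_k(M)$, and
\begin{equation}\label{mixed}
\sigma_k(M+N)\ge\sigma_k(M)+\tr(D\sigma_k(M)N).
\end{equation}

Sub and super solutions of \eqref{eq} are understood in the viscosity sense. A function touching a subsolution from above has Hessian in $\Gamma_k$ with $\sigma_k\ge1$. No function with Hessian in $\Gamma_k$ and $\sigma_k>1$ touches a supersolution from below. For convex functions, it suffices to use test functions with nonnegative Hessian \cite{ALL}. We say that $u$ satisfies $(S_\beta)$ if the supersolution condition holds whenever the test function has $|D\phi|>\beta$ at the contact point.

A solution is nonincreasing along every $y\in K_\infty$, so it is constant along the lines of $K$. Its restriction to the orthogonal complement of these lines is a solution in some dimension $n\ge k$, and its zero set contains no line. We use this reduction freely.

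\begin{lem}\label{basic}
Let $u$ be a solution. Then $|Du|\ge\beta$ outside $K$, and $\partial u(x)\subset\bar B_\beta$ for $x\in K$. Hence $u$ satisfies $(S_\beta)$. Moreover, $g=u-\beta\dist(\cdot,K)$ is a supersolution in $\RR^d$.
\end{lem}

\begin{proof}
The first two claims follow from \eqref{bc} and the convexity along the normal segments. Since $\dist(\cdot,K)$ is convex, $g$ is a supersolution outside $K$. On $K$, it is differentiable with zero gradient.

Suppose that $g-\phi$ has a strict local minimum, where $\phi$ is quadratic, $D^2\phi\in\Gamma_k$ and $\sigma_k(D^2\phi)>1$. For every small $\zeta$, the function $g-\phi-\zeta\cdot x$ has a local minimum nearby, and it must lie on $\partial K$. Thus $\zeta\in-D\phi(\partial K)$. This is impossible, because that set has measure zero.
\end{proof}

\begin{lem}\label{comp}
Let $u,v$ be solutions with the same $\beta$, and let $\Omega\subset\{u>0\}$ be bounded and open. Let $\psi$ be the sum of a convex $C^1$ function and a quadratic polynomial with Hessian in $\bar\Gamma_k$. If $\beta>0$, assume that $D\psi\cdot Du\ge0$ in $\Omega$. Then $u+\psi-v$ attains its maximum over $\bar\Omega$ on $\partial\Omega$.
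\end{lem}

\begin{proof}
Suppose that $(1+\epsilon)u+\psi-v$ has an interior maximum at $x$. If $\beta>0$, then $(1+\epsilon)Du+D\psi$ belongs to $\partial v(x)$ and has norm greater than $\beta$, so $v(x)>0$. Thus, for any $\beta\ge0$, $v$ is a supersolution near $x$. Replacing the convex part of $\psi$ by its tangent plane gives a test function with $\sigma_k\ge(1+\epsilon)^k$, a contradiction. Now let $\epsilon\to0$.
\end{proof}

In the next lemma, the Neumann constant costs only the width of the domain in one direction.

\begin{lem}\label{tilt}
Let $u$ be continuous and satisfy $(S_\beta)$. Let $\phi$ be quadratic, with $D^2\phi\in\Gamma_k$ and $\sigma_k(D^2\phi)>1$. Let $\xi$ be a unit eigenvector for $\lambda_1(D^2\phi)$. Then, for every bounded open set $\Omega$,
\[
\min_{\bar\Omega}(u-\phi)\ge\min_{\partial\Omega}(u-\phi)-\beta\osc_\Omega\,(\xi\cdot x).
\]
\end{lem}

\begin{proof}
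Let $s>\beta$. Suppose that both functions $u-\phi\mp s\,\xi\cdot x$ attain their minima at interior points $x_\pm$. Minimality gives $\xi\cdot(x_+-x_-)\ge0$, and $(S_\beta)$ gives $|D\phi(x_\pm)\pm s\xi|\le\beta$. Subtracting, we get
\[
\lambda_1(D^2\phi)\,\xi\cdot(x_+-x_-)+2s\le2\beta,
\]
which is false. So one of the minima is attained on $\partial\Omega$. Let $s\to\beta$.
\end{proof}

\begin{lem}\label{ell}
Let $G>0$ and $H>0$.
\begin{enumerate}[\rm(i)]
\item If $u$ is a subsolution with $0\le u\le H$ in $\{|x-x_0|_G<1\}$, then $\sigma_k(4HG)\ge1$.
\item Let $u$ satisfy $(S_\beta)$, let $\ell$ be affine, and let $a\ge1$. Suppose that
\[
u\ge\ell+H|x-x_0|_G-aH\ \text{ in }\RR^d,\qquad u(x_0)\le\ell(x_0)+aH.
\]
If $H\ge C(a)\beta^2$, then $\sigma_k(HG)\le C(a)$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), note that $u-2H|x-x_0|_G^2$ has an interior maximum.

For (ii), let $b=2a+2$, $\Omega=\{|x-x_0|_G<b\}$ and $\phi=\ell+Hb^{-2}|x-x_0|_G^2$. Then $u-\phi\ge(a+1)H$ on $\partial\Omega$, and $u-\phi\le aH$ at $x_0$. If $\sigma_k(D^2\phi)>1$, then $\lambda_1(G)\ge c/H$. The oscillation in Lemma \ref{tilt} is then at most $C\sqrt H$, so $H\le C\beta\sqrt H$. This is excluded by the hypothesis.
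\end{proof}

\section{The Rescaled Problem}

In this section, we introduce the limit equations and normalize the solutions.

We call $T>0$ \emph{balanced} if $\sigma_k(T)=1$ and $\lambda_k(T)\le2\lambda_d(T)$. For $M>0$, the $i$-th eigenvalue of $D\sigma_k(M)$ is at least $\lambda_1\cdots\lambda_k/\max\{\lambda_i,\lambda_k\}$. Hence
\begin{equation}\label{dsig}
D\sigma_k(M)\ge c\,\sigma_k(M)\,(M+\lambda_k(M)I)^{-1}.
\end{equation}
In particular, $D\sigma_k(T)\ge cT^{-1}$ for balanced $T$.

Let $P_T(M)=\sigma_k(T^{1/2}MT^{1/2})/\sigma_k(T)$. Let $\mathcal P_{d,k}$ be the closure of $\{P_T:T>0\}$ under convergence of coefficients, and let $\mathcal P$ be the closure of the $P_T$ with $T$ balanced. Then $\mathcal P$ is compact. Every $P\in\mathcal P$ satisfies $DP(I)\ge cI$ and \eqref{mixed}, and vanishes on matrices of rank less than $k$. Viscosity solutions of $P(D^2v)=1$ are defined with the hyperbolicity cone of $P$ in place of $\Gamma_k$. They are stable under convergence of $v$ and $P$, see \cite[Section 2]{ZZ}.

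\begin{thm}[Zhou-Zhu {\cite[Section 2 and Theorem 4.1]{ZZ}}]\label{ZZ}
Let $P\in\mathcal P_{d,k}$ with $DP(I)>0$.
\begin{enumerate}[\rm(i)]
\item If $M\ge0$ and $P(M)>0$, then $DP(M)>0$.
\item If $V$ is a subspace with $P(I_V\oplus0)>0$, then $P(\,\cdot\oplus0)$ is a positive multiple of an element of $\mathcal P_{\dim V,k}$.
\item Let $\Omega$ be bounded, open and convex. If $v\in C(\bar\Omega)$ is a convex viscosity solution of $P(D^2v)=1$ with $v=0$ on $\partial\Omega$, then $v$ is smooth and $D^2v>0$ in $\Omega$.
\end{enumerate}
\end{thm}

By (i), the equation is uniformly elliptic near a smooth convex solution. Savin's small perturbation theorem \cite{Sa07} and the Schauder estimates give the following.

\begin{thm}[Savin]\label{Sav}
Let $P_j\to P$ in $\mathcal P$. If viscosity solutions $v_j$ of $P_j(D^2v_j)=1$ converge locally uniformly in an open set to a smooth convex solution, then they converge in $C^3_{\rm loc}$.
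\end{thm}

In the next three lemmas, the equation is $P(D^2v)=1$ with $P\in\mathcal P$. By scaling, they also apply to $\sigma_k$.

\begin{lem}\label{entire}
If a convex function $v$ is a supersolution in $\RR^d$ and a subsolution outside a hyperplane, then it is a smooth solution in $\RR^d$.
\end{lem}

\begin{proof}
Let the hyperplane be $\{y_1=0\}$, and let $v-\phi$ have a strict local maximum. Then $v-\phi+\epsilon|y_1|$ has a local maximum nearby. It is not on the hyperplane, because $v$ is convex. Letting $\epsilon\to0$, we see that $v$ is a subsolution everywhere.

Subtract a linear function whose slope is in the relative interior of the domain of the Legendre transform. Then $v$ is coercive on some subspace $V$ and constant along $V^\perp$. At a point of twice differentiability we have $P(D^2v)=1$, so $P(I_V\oplus0)>0$. By (i) and (ii) of Theorem \ref{ZZ}, part (iii) applies to the sublevel sets of $v|_V$.
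\end{proof}

\begin{lem}\label{ray}
Let $\ell$ be linear and $\ell(y)>0$. There is no convex supersolution $w\ge\max\{-\ell,0\}$ in $\RR^d$ which is a subsolution in $\{\ell>0\}$ and vanishes on the ray $\{ty:t\ge0\}$.
\end{lem}

\begin{proof}
As $t\to\infty$, $w(\cdot+ty)$ would decrease to an entire solution $w_\infty$ with $w_\infty(0)=0$. It is smooth by Lemma \ref{entire}. For every $N$, the function $\frac12w_\infty-\frac14\ell+N\ell^2$ touches $w$ from below at $0$. By \eqref{mixed} and Theorem \ref{ZZ}(i), the value of $P$ on its Hessian tends to infinity with $N$. This is a contradiction.
\end{proof}

A \emph{weak solution} is a convex supersolution $v\ge0$ in $\RR^d$ which has a zero and is a subsolution in $\{v>0\}$.

\begin{lem}\label{strict}
If $v$ is a weak solution and $\{v=0\}$ contains no line, then $v$ is smooth and $D^2v>0$ in $\{v>0\}$.
\end{lem}

\begin{proof}
Let $\ell$ be a supporting affine function at a point $y_0$ with $v(y_0)>0$. The contact set $S=\{v=\ell\}$ contains no line, since otherwise $\{v=0\}$ would contain one.

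Suppose that $S$ has an exposed point $z$ with $v(z)>0$. Take an affine function $m$ with $m(z)=0$ and $m<0$ on $S\setminus\{z\}$. For small $\delta$ and then small $\epsilon$, the section $\{v<\ell+\epsilon(m+\delta)\}$ is a small neighborhood of $z$. By Theorem \ref{ZZ}(iii), $v$ is smooth there and $D^2v>0$. Hence $S=\{z\}=\{y_0\}$, and we are done.

Otherwise $v$ vanishes at all the extreme points of $S$, by Straszewicz's theorem. By \cite[Theorems 18.5 and 18.6]{Ro}, we can write $y_0=z+y$, where $z\in S$, $v(z)=0$, and $y$ is a recession direction of $S$. Then $v-\ell$, with the origin moved to $z$, contradicts Lemma \ref{ray}.
\end{proof}

We now construct the normalization. Its constants depend only on $d$ and, where indicated, on $r$.

\begin{lem}\label{norm}
Let $u\ge0$ be convex, with $u(0)=0$, and suppose that $\{u=0\}$ contains no line. Suppose that $u$ satisfies $(S_\beta)$ and is a subsolution in an open half-space whose boundary contains $0$. Then for every $H>C\beta^2$ there is a balanced matrix $T_H$ with the following properties, where $u^H(y)=H^{-1}u(\sqrt H\,T_H^{-1/2}y)$.
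\begin{enumerate}[\rm(i)]
\item $u^H\le1$ in $B_c$.
\item If $T>0$, $\lambda_k(T)\le2\lambda_d(T)$ and $u\le H$ in $\{x\cdot Tx\le H\}$, then $T_H\le CT$.
\item $u^H\le C(r)$ in $B_r$, provided that $H\ge C(r)\beta^2$.
\end{enumerate}
\end{lem}

\begin{proof}
The polar of $\{u\le H\}$ is a compact convex body containing $0$. Its support function is the gauge $\gamma$ of $\{u\le H\}$. By John's lemma, there are $G>0$ and $q\in\RR^d$ with
\[
q\cdot x+|x|_G\le\gamma(x)\le q\cdot x+d|x|_G,\qquad|q\cdot x|\le d|x|_G.
\]
By the convexity, $u\ge H(\gamma-1)$. Therefore
\begin{equation}\label{john}
u\le H\ \text{ in }\{|x|_G\le1/(2d)\},\qquad g:=u-Hq\cdot x\ge H(|x|_G-1).
\end{equation}
Half of this ellipsoid lies in the given half-space. So Lemma \ref{ell} gives $c\le\sigma_k(HG)\le C$. Let $T_H$ be the multiple of $H(G+\lambda_k(G)I)$ with $\sigma_k(T_H)=1$. The factor is comparable to $1$, and (i) follows.

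If $u(\pm x)\le H$, then $|x|_G\le1$. Under the hypothesis of (ii), this gives $HG\le T$ and $\lambda_k(HG)\le2\lambda_d(T)$, which proves (ii). By (i) and (ii),
\begin{equation}\label{mono}
T_{H'}/H'\le CT_H/H\quad\text{for }H'\ge H,\qquad T_H\le CT_{2H}.
\end{equation}

For (iii), we first prove a gradient estimate. Suppose that $u(x_0)\le H$ and $x_0\cdot T_Hx_0\le r^2H$, and let $p\in\partial g(x_0)$. Then $-H\le g(x_0)\le C(r)H$. Take convex combinations of \eqref{john} and the supporting plane at $x_0$, with weights $\frac14$ and $\frac34$ in both orders. We obtain
\[
g(x)\ge\tfrac12p\cdot(x-x_0)+\tfrac14|p\cdot(x-x_0)|+\tfrac14H|x-x_0|_G-C(r)H.
\]
Lemma \ref{ell}(ii) gives $\sigma_k(HG+H^{-1}p\otimes p)\le C(r)$. By \eqref{mixed} and \eqref{dsig}, $p\cdot T_H^{-1}p\le C(r)H$. The vector $Hq$ satisfies the same bound, and hence so does every element of $\partial u(x_0)$.

Now let $x\cdot T_Hx\le r^2H$ and $f(s)=u(sx)$ for $0\le s\le1$. Where $f(s)\ge H$, we apply the gradient estimate at the height $H'=f(s)$, using \eqref{mono}. It gives $f'(s)\le C(r)f(s)$. Hence $f(1)\le e^{C(r)}H$.
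\end{proof}

Note that $P_{T_H}(D^2u^H)=\sigma_k(D^2u)$ at corresponding points.

\begin{cor}\label{weak}
A weak solution $u$ for $\sigma_k$ is a solution of \eqref{eq}-\eqref{bc} with $\beta=0$. If its zero set has empty interior, then $u=p_A(\cdot-a)$ for some $A\in\mathcal A_k$.
\end{cor}

\begin{proof}
We may assume that $K=\{u=0\}$ contains no line. By Lemma \ref{strict}, it remains to show that $u$ is differentiable on $\partial K$.

Suppose that $0\in\partial K$ and that $q\ne0$ has maximal norm in $\partial u(0)$. Then $w=u-q\cdot x$ satisfies $w\ge\max\{-q\cdot x,0\}$ and $w(tq)=o(t)$ as $t\to0^+$. It is a subsolution in $\{q\cdot x>0\}$. Apply Lemma \ref{norm} to $w$ with $H\to0$. Since $w$ is locally Lipschitz, (ii) gives $T_H\le C/H$. Put
\[
q_H=T_H^{-1/2}q/\sqrt H,\qquad y_H=\sqrt H\,T_H^{1/2}q/|q|^2 .
\]
Then $y_H$ is bounded and $q_H\cdot y_H=1$. Also $w^H\ge\max\{-q_H\cdot y,0\}$, so $q_H$ is bounded by (iii). Finally, $w^H(sy_H)\to0$ for every $s\ge0$. A limit of $w^H$ contradicts Lemma \ref{ray}.

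If $K$ has empty interior, then $u$ is a smooth convex entire solution by Lemma \ref{entire}. It is quadratic by \cite{ZZ}, \cite{CY} and the J\"orgens-Calabi-Pogorelov theorem.
\end{proof}

\section{The Blow-down Limits}

In Sections 4 and 5, we assume that $2\le k\le d-1$, that $u$ is a solution with $\beta\ge0$, that $K$ contains no line, and that $0\in\partial K$. Constants may now depend on $u$.

If $K$ is unbounded, we fix a unit vector $\nu_0$ such that
\begin{equation}\label{nu}
\nu_0\in K_\infty,\qquad\nu_0\cdot z>0\quad\text{for all }z\in K_\infty\setminus\{0\}.
\end{equation}
Such a vector exists. Otherwise $K_\infty$ could be separated from the interior of its dual cone, which gives a nonzero $z\in K_\infty$ with $z\cdot z\le0$. Note that $\nu_0\cdot x$ is bounded below on $K$.

Put
\[
\tau_H=\lambda_d(T_H),\qquad R_H=\sqrt{H/\tau_H},\qquad L_H=\sqrt{\tau_H}\,T_H^{-1/2}.
\]
The change of variables in Lemma \ref{norm} is then $x=R_HL_Hy$. We have $\tau_H\le C$ and $0<L_H\le I$, and at least $d-k+1$ eigenvalues of $L_H$ are at least $1/\sqrt2$. By Lemma \ref{norm}(ii), $T_H/H\to0$ as $H\to\infty$. So the images of a fixed ball $B_r$ exhaust $\RR^d$.

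Let $H_j\to\infty$, and write the index $j$ for $H_j$. Along a subsequence,
\[
u^j\to v,\qquad P_{T_j}\to P,\qquad L_j\to L,\qquad R_j^{-1}L_j^{-1}K\to\Sigma .
\]
Here $\Sigma\subset\{v=0\}$ is closed and convex, and it contains $0$. We call $(v,P)$ a \emph{blow-down}.

\begin{lem}\label{lim}
The following statements hold.
\begin{enumerate}[\rm(i)]
\item $v$ is a supersolution in $\RR^d$ and a subsolution outside $\Sigma$.
\item $L\Sigma\subset K_\infty$.
\item $v$ is not nonincreasing along any nonzero vector of $\ker L$.
\item For $z\in K_\infty$, the vectors $L_H^{-1}z$ stay bounded as $H\to\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (ii) and the subsolution property are immediate.

Suppose that a function with Hessian $M\ge0$ and $P(M)>1$ touches $v$ from below. For small $\delta>0$, a quadratic polynomial with Hessian $M-\delta I$ touches $v$ strictly. In the variable $x$, its Hessian is $X_j=T_j^{1/2}(M-\delta I)T_j^{1/2}$. For large $j$, we have $P_{T_j}(M-sI)>1$ for $0\le s\le2\delta$. Hence $\sigma_k(X_j)>1$, and both $X_j$ and $X_j-\delta T_j$ belong to $\Gamma_k$. Taking the trace, we get $\lambda_1(X_j)\ge\delta\lambda_1(T_j)/d$. The corresponding unit eigenvector $\xi$ satisfies
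\[
|T_j^{-1/2}\xi|=\frac{|(M-\delta I)T_j^{1/2}\xi|}{\lambda_1(X_j)}\le\frac{C}{\sqrt{\lambda_1(T_j)}}\le C.
\]
We apply Lemma \ref{tilt} in the image of a small ball around the contact point. The error is $O(\beta\sqrt{H_j})$, while strict touching gives a gap of order $H_j$. This contradiction proves (i).

For (iii), take a subsequence along which the eigenbases of $T_j$ converge. Then $P(M)=\sum_{|I|=k}\alpha_I\det M_I$, where $\alpha_I=\lim\prod_{i\in I}\lambda_i(T_j)$. The space $\ker L$ is spanned by the eigenvectors with $\lambda_i(T_j)/\tau_j\to\infty$. We have $\alpha_I=0$ unless $I$ contains all these indices. So $P(M)=0$ whenever $M$ annihilates a nonzero vector $\xi\in\ker L$.

Suppose that $v$ is nonincreasing along such a $\xi$. The open set $\{y:Ly\notin K_\infty\}$ is nonempty, invariant along $\xi$, and disjoint from $\Sigma$. In this set, $\lim_{t\to\infty}v(\cdot+t\xi)$ is a convex subsolution which is constant along $\xi$. This is impossible at a point of twice differentiability.

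Finally, $u^j$ is nonincreasing along $L_j^{-1}z$. If these vectors were unbounded, a limit of their directions would contradict (iii).
\end{proof}

The following proposition is the key step.

\begin{prop}\label{thin}
The set $\Sigma$ has empty interior.
\end{prop}

\begin{proof}
Suppose not. A subsolution cannot vanish on an open set, so $\Sigma=\{v=0\}$ and $v$ is a weak solution. We consider two cases.

Case 1. $\tau_j\ge c>0$ along a subsequence. Then $T_j$ is bounded, $L$ is invertible, and $\Sigma=L^{-1}K_\infty$ is a cone. Take $z\in\partial\Sigma$ at which the supporting hyperplane is unique. The function $\lim_{t\to\infty}v(\cdot+tz)$ vanishes on the tangent half-space of $\Sigma$ at $z$. By the convexity, it depends on one variable only. It is also a subsolution in the opposite half-space. Since $k\ge2$, this is a contradiction.

Case 2. $\tau_j\to0$. By (ii) and (iii) of Lemma \ref{lim}, $\Sigma$ contains no line and $\Sigma\cap\ker L$ is compact. By Lemma \ref{strict}, $v$ is smooth and $D^2v>0$ outside $\Sigma$.

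Let $W$ be the range of $L$, so that $\dim W\ge d-k+1\ge2$. The cone $K_\infty\cap W$ contains $L\Sigma$, so it has interior in $W$. It contains no line. Choose $e\ne0$ on its relative boundary and $e_0$ in its relative interior. Then
\begin{equation}\label{out}
e_\epsilon:=e-\epsilon e_0\notin K_\infty\quad\text{for every }\epsilon>0.
\end{equation}
By Lemma \ref{lim}(iv), we may assume that $L_j^{-1}e\to\hat e\ne0$, and $L_j^{-1}e_0$ is bounded. The function $v$ is nonincreasing along $\hat e$. By the strict convexity, $\partial_{\hat e}v<0$ outside $\Sigma$.

Fix $\rho$ with $\Sigma\cap\ker L\subset B_\rho$. By \eqref{nu}, $\nu_0\cdot Ly>0$ on $\Sigma\cap\partial B_\rho$. Hence there are $c_0,c_1>0$ such that the compact set
\[
Z=\{y\in\partial B_\rho:\ \nu_0\cdot Ly\le c_0\}
\]
is disjoint from $\Sigma$, and $\partial_{\hat e}v\le-2c_1$ on $Z$.

For $0<\epsilon\le1$, put $w=u(\cdot+e_\epsilon)-u$ and $f_j(y)=(R_j/H_j)\,w(R_jL_jy)$. Then $f_j(y)$ is the average of the derivative of $u^j$ in the direction $L_j^{-1}e_\epsilon$ over a segment whose length tends to zero. The functions $u^j$ are locally uniformly Lipschitz and nonincreasing along $L_j^{-1}e$. Their gradients converge to $Dv$ uniformly near $Z$. Therefore, for large $j$,
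\[
f_j\le C\epsilon\ \text{ on }\partial B_\rho,\qquad f_j\le-c_1+C\epsilon\ \text{ on }Z,
\]
with $C$ independent of $\epsilon$.

Choose $C_0$ such that $\ell(x):=\nu_0\cdot x+C_0\ge0$ on $K-e_\epsilon$ for all $\epsilon\le1$. Then $\ell(R_jL_jy)/R_j\to\nu_0\cdot Ly$. Fix $\eta=c_1/(4\rho)$, and then fix $\epsilon$ with $C\epsilon\le\min\{c_1/4,\eta c_0/2\}$. Considering $Z$ and $\partial B_\rho\setminus Z$ separately, we get $f_j\le\eta\,\ell(R_jL_jy)/R_j$ on $\partial B_\rho$ for large $j$. Since $H_j/R_j^2=\tau_j$, this says that
\begin{equation}\label{lin}
u(\cdot+e_\epsilon)-u\le\eta\,\tau_j\,\ell
\end{equation}
on the boundary of the ellipsoid $R_jL_jB_\rho$.

Inequality \eqref{lin} also holds where $u(\cdot+e_\epsilon)=0$. Moreover, $\nu_0\cdot Du\le0$, because $\nu_0\in K_\infty$. So Lemma \ref{comp} applies with $\psi=-\eta\tau_j\ell$, and \eqref{lin} holds in the whole ellipsoid. Letting $j\to\infty$, we obtain $u(\cdot+e_\epsilon)\le u$ in $\RR^d$. Hence $K+e_\epsilon\subset K$, which contradicts \eqref{out}.
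\end{proof}

\begin{prop}\label{quad}
Every blow-down $v$ is a quadratic form, and $\dim\Sigma\le d-k$. For every $\epsilon>0$ and all large $H$,
\begin{equation}\label{eps}
H^{-\epsilon}I\le T_H\le H^\epsilon I.
\end{equation}
\end{prop}

\begin{proof}
By Proposition \ref{thin} and Lemma \ref{entire}, every blow-down is a smooth entire solution. The set of blow-downs is compact for locally uniform convergence. By Theorem \ref{Sav}, it is compact in $C^3_{\rm loc}$. In particular, $v\le C|y|^2$ and $|D^3v|\le C$ in $B_1$, with one constant for all blow-downs.

Fix $\Lambda\ge1$. For large $H$, it follows that $u^{\Lambda H}\le1/\Lambda$ in $B_{c/\sqrt\Lambda}$. By Lemma \ref{norm}(ii), $T_H\le C_1T_{\Lambda H}$. Write $T_{\Lambda H}=T_H/C_1+N$ with $N\ge0$. Then \eqref{mixed} and \eqref{dsig} give $\tr(T_H^{-1}N)\le C$. Thus
\begin{equation}\label{slow}
T_{\Lambda H}\le CT_H\quad\text{for }H\ge H(\Lambda),
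\end{equation}
where $C$ does not depend on $\Lambda$.

Taking $\Lambda$ large and iterating, we get the upper bound in \eqref{eps}. The lower bound follows from it, because $T_H$ is balanced.

Let $v$ and $v'$ be blow-downs along $H_j$ and $\Lambda H_j$. By \eqref{slow}, $v(y)=\Lambda v'(Jy/\sqrt\Lambda)$ for a matrix $J$ with $|J|\le C$. Hence $|D^3v|\le C/\sqrt\Lambda$ in $B_{c\sqrt\Lambda}$. Letting $\Lambda\to\infty$, we see that $v$ is quadratic. Its Hessian has rank at least $k$, and $\Sigma$ lies in the kernel.
\end{proof}

\section{The Asymptotic Behavior}

In this section, we obtain a power rate for the thinness of $K$ and deduce \eqref{rate}.

\begin{lem}\label{width}
For every large $t$, the set $K\cap B_t$ lies within distance $Ct^{2/3}$ of a linear subspace of dimension $d-k$.
\end{lem}

\begin{proof}
We may assume that $K$ is unbounded. Fix $e\in K_\infty\setminus\{0\}$ and put $h=u-u(\cdot+e)\ge0$. The function $h(-te)$ is nondecreasing in $t$, and it is positive for large $t$. We claim that there is $c>0$ such that, for every $\theta\in(0,1)$,
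\begin{equation}\label{har}
\liminf_{t\to\infty}\frac{h(-\theta te)}{h(-te)}\ge c.
\end{equation}

Let $t_j\to\infty$. By \eqref{mono}, we can choose $H_j$ with $R_j\le t_j\le CR_j$. We pass to a blow-down. By Lemma \ref{lim}(iv), the rescaled points $-(t_j/R_j)L_j^{-1}e$ converge to some $y_0$ with $|y_0|\le C$. By Lemma \ref{lim}(ii), $\dist(y_0,\Sigma)\ge\dist(-e,K_\infty)>0$, and $\theta y_0\notin\Sigma$.

By Theorem \ref{Sav}, the rescaled function $h/h(-t_je)$ solves a linear equation whose coefficients converge to the constant matrix $DP(D^2v)$ outside $\Sigma$. These matrices range over a compact set of positive definite matrices. By the Harnack inequality, a subsequence converges in $\RR^d\setminus\Sigma$ to a positive solution $\bar h$ of the limit equation, with $\bar h(y_0)=1$.

Since $\dim\Sigma\le d-2$, the set $\Sigma$ is polar. So $\bar h$ extends to a nonnegative superharmonic function in $\RR^d$ for the limit operator. The mean value inequality on a large ellipsoid centered at $\theta y_0$, and the mean value equality on a small one centered at $y_0$, give $\bar h(\theta y_0)\ge c$. This proves \eqref{har}.

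Iterating \eqref{har} with $\theta$ small, we get $h(-te)\le Ct^\epsilon$ for every $\epsilon>0$. Summing, we get $u(-te)\le Ct^{1+\epsilon}$. By \eqref{eps} and Lemma \ref{norm}(i), also $u\le Ct^{1+\epsilon}$ in $B_{\sqrt t}$. By the convexity, $u\le Ct^{1+\epsilon}$ on the convex set
\[
S=\tfrac13(K\cap B_t)+\tfrac13B_{\sqrt t}-Nte .
\]
By \eqref{nu}, $S$ is disjoint from $K$ if $N$ is a large fixed number.

Let $a_1\le\dots\le a_d$ be the semi-axes of the John ellipsoid of $S$. Then $a_1\ge c\sqrt t$, while Lemma \ref{ell}(i) gives $a_1\cdots a_k\le Ct^{k(1+\epsilon)/2}$. Hence $a_k\le Ct^{2/3}$ for small $\epsilon$. Since $0\in K$, the lemma follows.
\end{proof}

\begin{prop}\label{asym}
There exists $A\in\mathcal A_k$ such that \eqref{rate} holds.
\end{prop}

\begin{proof}
Let $E=\{x\cdot T_Hx<H\}$ and $R=R_H$, so that $E\subset B_R$. Let $z$ be the viscosity solution of $\sigma_k(D^2z)=1$ in $E$ with $z=u$ on $\partial E$, see \cite{CNS}. Lemma \ref{basic} and the comparison principle give $z\le u+\beta R$.

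Let $V$ be the subspace of Lemma \ref{width} for $t=R$, and let $\rho=CR^{2/3}$. The function $\chi=\rho\,(\rho^2+\dist(x,V)^2)^{1/2}$ is convex. On $K\cap B_R$, it has $k$ Hessian eigenvalues bounded below by a positive constant. Hence $u+C\chi$ is a subsolution in $E$. Using \eqref{eps}, we obtain
\[
|u-z|\le CR^{5/3}\le CH^{5/6+\epsilon}\quad\text{in }E.
\]

So the rescalings of $z$ have the same limits in $B_1$ as $u^H$. By Theorem \ref{Sav}, their third derivatives are bounded in $B_{1/2}$. By \eqref{eps}, $|D^3z|\le CH^{-1/2+2\epsilon}$ in $B_r$ for $r\le\frac12H^{(1-\epsilon)/2}$.

Given a large $r$, take $H=r^{9/4}$. Let $Q_r$ be the second order Taylor polynomial of $z$ at $0$. For small $\epsilon$,
\[
|u-Q_r|\le Cr^3H^{-1/2+2\epsilon}+CH^{5/6+\epsilon}\le Cr^{19/10}\quad\text{in }B_r.
\]
Summing the differences $Q_{2r}-Q_r$ over dyadic $r$, we see that $D^2Q_r$ converges to a matrix $A$, and that \eqref{rate} holds. We have $\sigma_k(A)=1$ since $\sigma_k(D^2Q_r)=1$, and $A\ge0$ since $u\ge0$.
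\end{proof}

\section{The Difference of Two Solutions}

For a closed convex cone $\Sigma$ and $\Lambda\ge2$, put
\[
\mathcal O_\Lambda=\{x\in\bar B_\Lambda:\ \dist(x,\Sigma)\ge1/2\}.
\]
The equation is not uniformly elliptic near the zero sets. The next lemma controls that region from outside.

\begin{lem}\label{tube}
Let $u,v$ be solutions with the same $\beta$, let $w=u-v$, and let $\dim\Sigma\le d-k$. If $\beta>0$, assume that $\{u=0\}$ meets $B_{1/2}$ and has recession cone $\Sigma$. Then
\[
\sup_{B_1}w^+\le\sup_{\mathcal O_\Lambda}w^++C(d)\,\Lambda^{-2}\sup_{B_\Lambda}w^+.
\]
\end{lem}

\begin{proof}
Take $z\in B_{1/2}$, with $u(z)=0$ if $\beta>0$. Put
\[
\psi=N\dist(x-z,\Sigma)^2-|x-z|^2 .
\]
Let $V$ be the span of $\Sigma$. Then $\psi$ is the sum of a convex $C^1$ function and $N\dist(x-z,V)^2-|x-z|^2$. The latter has Hessian in $\Gamma_k$ for $N=N(d)$ large.

If $\pi$ is the projection of $x-z$ onto $\Sigma$, then $D\psi=2(N-1)(x-z)-2N\pi$. When $\beta>0$, we have $Du\cdot(x-z)\ge0$ and $Du\cdot\pi\le0$. So $D\psi\cdot Du\ge0$.

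We apply Lemma \ref{comp} to $t\psi$, with $t=4\Lambda^{-2}\sup_{B_\Lambda}w^+$, in
\[
\Omega=\{x\in B_\Lambda:\ u(x)>0,\ \dist(x-z,\Sigma)<1\}.
\]
On $\bar\Omega$ we have $\psi\le N-|x-z|^2$. Hence $w+t\psi\le\sup_{\mathcal O_\Lambda}w^++tN$ on $\partial\Omega$, and therefore in $\Omega$. Since $\psi\ge-4$ in $B_1$, the lemma follows.
\end{proof}

Let $A\in\mathcal A_k$, and let $\Sigma\subset\ker A$ be a closed convex cone. Consider pairs of solutions $u_j,v_j$ with a common constant $\beta_j$, such that for some $\epsilon_j\to0$:
\begin{enumerate}[(a)]
\item $|u_j-p_A|+|v_j-p_A|\le\epsilon_j(1+|x|^2)$ in $\RR^d$;
\item $\dist(x,\Sigma)\le\epsilon_j(1+|x|)$ on the zero sets of $u_j$ and $v_j$;
\item if $\beta_j>0$, both zero sets meet $B_{1/2}$ and have recession cone $\Sigma$.
\end{enumerate}
These conditions are preserved by the rescaling $u\mapsto u_r$ for $r\ge1$.

\begin{lem}\label{growth}
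Assume {\rm(a)-(c)}, and let $\mu\in(0,1)\cup(1,2)$. Suppose that $w_j=u_j-v_j\not\equiv0$ and that $w_j=o(|x|^\mu)$ at infinity for each $j$. Put $M_j(r)=\sup_{B_r}|w_j|$. Then, along a subsequence,
\[
M_j(r)\le Cr^\mu M_j(1)\quad\text{for all }r\ge1,
\]
and $w_j/M_j(1)$ converges in $C^1_{\rm loc}(\RR^d\setminus\Sigma)$ to a nonzero affine function. This function is constant if $\mu<1$.
\end{lem}

\begin{proof}
Let $r_j$ maximize $r^{-\mu}M_j(r)$ on $[1,\infty)$, and put $\omega_j(x)=w_j(r_jx)/M_j(r_j)$. Then
\begin{equation}\label{pow}
\sup_{B_1}|\omega_j|=1,\qquad\sup_{B_s}|\omega_j|\le s^\mu\quad\text{for }s\ge1/r_j.
\end{equation}
By Theorem \ref{Sav}, $\omega_j$ solves a linear equation whose coefficients converge to $D\sigma_k(A)>0$ in $C^1_{\rm loc}(\RR^d\setminus\Sigma)$. So a subsequence converges in $C^1_{\rm loc}(\RR^d\setminus\Sigma)$ to a solution $\omega$ of the limit equation.

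This solution is bounded near $\Sigma$, and $\dim\Sigma\le d-2$. Hence it extends to an entire solution. By \eqref{pow}, it is a polynomial of degree less than $\mu$. Lemma \ref{tube}, applied to $\pm\omega_j$, gives
\[
1\le\sup_{\mathcal O_\Lambda}|\omega|+C\Lambda^{\mu-2}.
\]
Taking $\Lambda$ large, we get $\omega\not\equiv0$.

If $r_j\to\infty$, then \eqref{pow} gives $|\omega|\le|x|^\mu$ everywhere, which forces $\omega\equiv0$. So we may assume that $r_j$ converges. Since $\omega$ does not vanish on any ball, $M_j(1)\ge cM_j(r_j)$. Both conclusions follow.
\end{proof}

\begin{lem}\label{sign}
Let $u,v$ be solutions with the same $\beta$, which satisfy \eqref{rate} with the same $A$. Suppose that their zero sets have the same recession cone $\Sigma$, and that $u-v=o(|x|^\mu)$ for some $\mu\in(0,1)$. Then $u\ge v$ or $u\le v$ in $\RR^d$.
\end{lem}

\begin{proof}
Suppose that $w=u-v$ changes sign, and put $m_\pm(R)=\sup_{B_R}w^\pm$. For every sequence $R_j\to\infty$, the pairs $u_{R_j},v_{R_j}$ satisfy (a)-(c). Fix $\Lambda$. By Lemma \ref{growth}, $w$ has a strict sign on $R\,\mathcal O_\Lambda$ for all large $R$.

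Lemma \ref{tube}, applied to the part of $w$ which vanishes there, gives
\[
m_+(R)\,m_-(R)\le C\Lambda^{-2}\,m_+(\Lambda R)\,m_-(\Lambda R).
\]
Choose $\Lambda$ with $\Lambda^2/C>\Lambda^{2\mu}$. Iterating, we contradict $m_+m_-=o(R^{2\mu})$.
\end{proof}

We can now prove the two theorems that hold for all $\beta\ge0$.

\begin{proof}[Proof of Theorem \ref{B}]
After removing the lines of $K$, the dimension is still at least $k+1$. So we may assume that $K$ contains no line. Proposition \ref{asym} gives \eqref{rate}, and hence $K_\infty\subset\ker A$.

Let $e\in\ker A$ and $r=1+|x|$. By the convexity and \eqref{rate},
\begin{equation}\label{diff}
|u(x+e)-u(x)|\le\max_\pm\frac{u(x\pm re)-u(x)}{r}\le Cr^{9/10}.
\end{equation}
By Lemma \ref{sign}, $u(\cdot+e)$ and $u$ are ordered. So $e\in K_\infty$ or $-e\in K_\infty$.

Thus the unit sphere of $\ker A$ is the union of its intersections with $K_\infty$ and $-K_\infty$. These sets are closed, disjoint and opposite to each other. Therefore either $\ker A=\{0\}$, or $\ker A$ is a line and $K_\infty$ is a ray in it.
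\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
By Theorem \ref{B}, $\{u=0\}$ has recession cone $\{te:t\ge0\}$, where $e$ spans $\ker A$. The function $v$ satisfies \eqref{rate} with the same $A$. By the convexity, $u(-te)\ge ct$ for large $t$, so $v(-te)\to\infty$. Hence $\{v=0\}$ contains no line, and by Theorem \ref{B} it has the same recession cone.

By \eqref{diff} and Lemma \ref{sign}, for every $t\in\RR$ we have $v(\cdot+te)\ge u$ or $v(\cdot+te)\le u$. Each inequality holds on a closed set of $t$. Comparing the zero sets, we see that the first fails for large positive $t$ and the second fails for large negative $t$. Since $\RR$ is connected, both hold for some $t$.
\end{proof}

\section{Proof of Theorem \ref{A}}

In this section $\beta=0$. We first treat zero sets without lines in dimension $d\ge k+1$, beginning with the bounded ones. The barrier below is similar to that of \cite{EY}.

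\begin{lem}\label{bdd}
Let $d\ge k+1$, and let $A\in\mathcal A_k$ be positive definite. There is a solution $U_{A,0}=p_A-1+o(1)$, whose zero set is compact with nonempty interior. Every solution which satisfies \eqref{rate} and whose zero set has nonempty interior is equal to $\kappa^2U_{A,0}((x-a)/\kappa)$ for some $\kappa>0$ and $a\in\RR^d$.
\end{lem}

\begin{proof}
Let $\rho^2=x\cdot D\sigma_k(A)^{-1}x$, and choose $\rho_0$ with $\{p_A\le1\}\subset\{\rho<\rho_0\}$. Put
\[
\underline u=\max\{p_A-1,0\},\qquad\bar u=\min\{p_A,\ p_A-1+(\rho_0/\rho)^{d-2}\}.
\]
The function $\rho^{2-d}$ solves the equation linearized at $A$. By the concavity of $\sigma_k^{1/k}$, $\bar u$ is a supersolution. Also $\bar u\ge\underline u$.

Let $U$ be the least lower semicontinuous supersolution above $\underline u$. The map $M\mapsto\sigma_k(M^{-1})^{1/k}$ is convex on positive definite matrices, being the reciprocal of the concave function $(\sigma_d/\sigma_{d-k})^{1/k}$. By Alvarez-Lasry-Lions \cite{ALL}, the convex envelope of the coercive supersolution $U$ is then a supersolution. This envelope lies above $\underline u$, so $U$ is convex.

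By Perron's argument, $U$ is a subsolution where $U>\underline u$. It is also one where $U=\underline u>0$, since $p_A-1$ touches it from below there. So $U$ is a weak solution with $\underline u\le U\le\bar u$. It is not a polynomial. By Corollary \ref{weak}, $U_{A,0}=U$ has the stated properties.

Now let $u$ be as in the second statement. Its zero set is bounded, and $D^2u\to A$ at infinity by Theorem \ref{Sav}. Li-Li-Yuan \cite[Theorem 2.1]{LLY} proved that, for $d\ge3$, an exterior solution with bounded Hessian of a concave uniformly elliptic equation is a quadratic polynomial up to $O(|x|^{2-d})$. Hence $u=p_A(x-a)+c+o(1)$.

If $c\ge0$, Lemma \ref{comp} gives $u\ge p_A(\cdot-a)$, and the zero set is a point. So $c=-\kappa^2<0$, and Lemma \ref{comp} gives $u=\kappa^2U((x-a)/\kappa)$.
\end{proof}

The unbounded solutions are limits of bounded ones, viewed from a tip.

\begin{lem}\label{exist}
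Let $A\in\mathcal A_k$ with $\ker A=\RR e$ and $|e|=1$. Then there is a solution $U_{A,e}$ which satisfies \eqref{data} and whose zero set has nonempty interior.
\end{lem}

\begin{proof}
We first claim that there are $\epsilon,C>0$ with the following property. Let $A'\in\mathcal A_k$ be positive definite, with $|A'-A|\le\epsilon$. Let $v$ be a solution with $v-p_{A'}=O(|x|)$, and put $M(r)=\sup_{B_r}|v-p_{A'}|$. Then
\begin{equation}\label{claim}
M(r)\le\epsilon r^2\ \text{ for all }r\ge1\quad\Longrightarrow\quad M(r)\le Cr^{3/2}M(1)\ \text{ for all }r\ge1.
\end{equation}
Indeed, a sequence of counterexamples $(v,p_{A'})$ with $\epsilon\to0$ and $C\to\infty$ would satisfy (a)-(c) with $\Sigma=\RR e$. This contradicts Lemma \ref{growth} with $\mu=3/2$.

Take positive definite $A_j\in\mathcal A_k$ with $A_j\to A$. Let $v_j$ be a translate of $U_{A_j,0}$ whose zero set contains $0$ and lies in $\{x\cdot e\ge0\}$. Define $M_j$ as above, with $A'=A_j$.

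The inequality $M_j(r)\le\epsilon r^2$ holds for large $r$. It cannot hold for all $r>0$. Otherwise, rescaling \eqref{claim} would give $M_j(s)\le C(s/r)^{3/2}\epsilon r^2$ for all $r<s$, and hence $M_j\equiv0$. So there is a largest $r$ with $M_j(r)=\epsilon r^2$. We rescale so that this radius is $1$.

By \eqref{claim}, a subsequence of $v_j$ converges to a weak solution $U$ with
\[
U(0)=0,\qquad\sup_{B_1}|U-p_A|=\epsilon,\qquad U=p_A+O(|x|^{3/2}).
\]
A nonnegative quadratic polynomial cannot have these three properties. By Corollary \ref{weak}, $U$ is a solution whose zero set has interior.

Since $U$ is a subsolution in $\{x\cdot e<0\}$, its zero set lies in $\{x\cdot e\ge0\}$. Any line in the zero set would be parallel to $\ker A$, so there is none. By Theorem \ref{B}, the recession cone is $\{te:t\ge0\}$.
\end{proof}

\begin{lem}\label{uniq}
Let $A$ and $e$ be as in Lemma \ref{exist}. Let $u,v$ be solutions satisfying \eqref{rate}, whose zero sets have recession cone $\Sigma=\{te:t\ge0\}$. Then $v=\kappa^2u((x-a)/\kappa)$ for some $\kappa>0$ and $a\in\RR^d$.
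\end{lem}

\begin{proof}
We divide the proof into two steps.

Step 1. We study the convex $C^1$ function $m_u(t)=\min\{u(x):x\cdot e=-t\}$. For large $t$, both $m_u$ and $m_u'$ are positive. Let $x_u(t)$ be a minimum point. Then
\[
Du(x_u(t))=-m_u'(t)e,
\]
and \eqref{rate} gives $m_u(t)=o(t^2)$ and $x_u(t)=-te+o(t)$.

Let $h=u-u(\cdot+e)$. By \eqref{diff} and Lemma \ref{growth}, $h(tx)/h(-te)\to1$ locally uniformly in $\RR^d\setminus\Sigma$ as $t\to\infty$. By the convexity, $h(x_u(t))\le m_u'(t)\le h(x_u(t)-e)$. Hence $m_u'(\theta t)/m_u'(t)\to1$ for every $\theta>0$. Since $m_u'$ is monotone, integration gives $tm_u'(t)/m_u(t)\to1$. Therefore
\begin{equation}\label{slope}
g_u(t):=\frac{m_u'(t)}{\sqrt{m_u(t)}}=(1+o(1))\frac{\sqrt{m_u(t)}}{t}\longrightarrow0.
\end{equation}
The same holds for $v$.

Step 2. We match the two solutions to first order at a distant point. Let $R\to\infty$. By \eqref{slope} and the continuity of $g_u$, we can choose $s=s(R)\to\infty$ with $g_u(s)=g_v(R)$. Put
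\[
\kappa=\sqrt{m_v(R)/m_u(s)},\qquad a=x_v(R)-\kappa x_u(s),\qquad\tilde u(x)=\kappa^2u((x-a)/\kappa).
\]
Then $\tilde u$ and $v$ have the same value and the same gradient at $x_v(R)$. By \eqref{slope}, $\kappa s/R\to1$. Hence $\kappa/R\to0$ and $a/R\to0$. So the pairs $\tilde u_R,v_R$ satisfy (a)-(c), and each difference is $O(|x|^{19/10})$.

Suppose that $\tilde u\not\equiv v$ for a sequence $R\to\infty$. By Lemma \ref{growth} with $\mu=39/20$, the normalized differences converge in $C^1$ near $-e$ to a nonzero affine function. But $x_v(R)/R\to-e$, so this function vanishes at $-e$ together with its gradient. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Given $(A,e)$, we construct $U_{A,e}$ on the space $\operatorname{range}A+\RR e$ and extend it by a constant in the orthogonal directions. If this space has dimension at least $k+1$, we use Lemma \ref{bdd} or Lemma \ref{exist}. Otherwise $e=0$ and $A$ has rank $k$, and we take
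\[
U_{A,0}(x)=\int_0^{|x|_A}\max\{r^k-1,0\}^{1/k}\,dr .
\]

Conversely, let $u$ be a solution. We remove the lines of $K$, and let $n\ge k$ be the remaining dimension.

If $n=k$, then $u$ is a convex solution of $\det D^2u=\chi_{\{u>0\}}$ in $\RR^k$. By Jin-Tu-Xiong \cite[Corollary 1.2]{JTX}, it is quadratic, or it is affine equivalent to $\int_0^{|y|}\max\{r^k-1,0\}^{1/k}dr$ or to $\varpi$. These are the cases (i), (ii) and (iii), respectively.

Let $n\ge k+1$. By Lemma \ref{basic}, $u$ is a weak solution. If $K$ has empty interior, Corollary \ref{weak} gives (i). Otherwise, Theorem \ref{B} provides the pair $(A,e)$, and Lemma \ref{bdd} or Lemma \ref{uniq} gives (ii).

The three cases are distinguished by the interior of $K$ and by the growth of $u$. In case (ii), the pair $(A,e)$ is determined by \eqref{data}.
\end{proof}

\end{document}
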